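\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\pr}{\mathsf{P}}
\newcommand{\ep}{\mathsf{E}}
\newcommand{\Cov}{\mathsf{Cov}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\U}{\mathcal{U}}

\begin{document}

\begin{center}
{\Large On strong approximation of empirical processes\\ of stationary sequences}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.} We approximate the empirical process of a stationary function of
i.i.d.\ variables by a Kiefer process. The almost sure error is $O((\log n)^6)$ if the
dependence decays geometrically, and $n^{1/p+o(1)}$ if it decays like $k^{-p}$ for some
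$p>2$. The exponent $1/p$ is optimal. The proof combines $m$-dependent approximation with a
Gaussian coupling for dependent vectors of high dimension.

\medskip
\noindent{\bf Keywords:} empirical process, Kiefer process, strong approximation,
$m$-dependent approximation.

\medskip
\noindent{\bf AMS 2020 subject classification:} 60F17; 60G10; 62G30

\section{Introduction}

Consider a real stationary sequence of the form
\begin{equation}\label{model}
X_k=g\big((\varepsilon_{k-j})_{j\in\Z}\big),\qquad k\in\Z,
\end{equation}
where the innovations $\varepsilon_k$ are i.i.d.\ and $g$ is measurable. Linear processes,
GARCH models, contracting random recursions and lacunary sequences such as $2^k\xi\bmod 1$
can all be written in this way. Let $F$ be the distribution function of $X_0$, and define the
empirical process and its long-run covariance by
\[
R(x,n)=\sum_{k=1}^n\big(I\{X_k\le x\}-F(x)\big),\qquad
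\Gamma(x,y)=\sum_{k\in\Z}\Cov\big(I\{X_0\le x\},I\{X_k\le y\}\big).
\]
By a Kiefer process with covariance $\Gamma$ we mean $K(x,n)=\sum_{k=1}^nB_k(F(x))$, where
the $B_k$ are i.i.d.\ centered Gaussian elements of $C[0,1]$ and
$\ep B_1(F(x))B_1(F(y))=\Gamma(x,y)$. We ask for which rates $r_n$ one can construct $K$, on
an enlarged probability space, so that
\begin{equation}\label{goal}
\sup_{x\in\R}|R(x,n)-K(x,n)|=O(r_n)\quad\mbox{a.s.}
\end{equation}

For i.i.d.\ observations, Kiefer \cite{kiefer} obtained $r_n=n^{1/3}(\log n)^{2/3}$, and
Koml\'os, Major and Tusn\'ady \cite{kmt} (KMT) reduced this to $(\log n)^2$. The study of
dependent observations goes back to Berkes and Philipp \cite{bp}, who proved (\ref{goal})
with $r_n=n^{1/2}(\log n)^{-\lambda}$, for some $\lambda>0$, under strong mixing. Berkes,
H\"ormann and Schauer \cite{bhs} obtained a rate of the same form for sequences that are
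close to $m$-dependent ones, including many models of type (\ref{model}). Dedecker,
Merlev\`ede and Rio \cite{dmr1} reached $n^{1/2-\lambda}$ under a weak dependence condition.
For absolutely regular sequences with coefficients $O(k^{1-p})$, the same authors
\cite{dmr2} obtained the optimal order $n^{1/p}$, up to logarithms, in the range
$2<p\le3$. As far as we know, no general theorem for dependent sequences goes below
Kiefer's exponent $1/3$, however fast the dependence decays.

Much more is known for partial sums. Berkes, Liu and Wu \cite{blw} extended the KMT rate
$o(n^{1/p})$ to functions of i.i.d.\ variables. Merlev\`ede and Rio \cite{mr} obtained
$O(\log n)$ for geometrically ergodic Markov chains, and powers of $\log n$ are available for
dynamical systems and other rapidly mixing models \cite{cdkm,cdm}. These results concern a
fixed observable, whereas (\ref{goal}) involves a number of indicators that grows like a
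power of $n$. The dyadic construction of \cite{kmt} handles them because the count in one
half of a cell, given the coarser counts, is binomial. Dependence destroys this property.
Moreover, $\Gamma$ can be very degenerate. For $X_k=2^k\xi\bmod1$, every function of the
form $h(x)-h(2x\bmod 1)$ has long-run variance zero.

In this paper we prove a KMT-type theorem for the empirical process of (\ref{model}). Our
starting point is the method that Lin and Liu \cite{ll} developed for the maximum of the
periodogram. They replace each observation by its conditional expectation given the nearby
innovations. A martingale decomposition, truncation and an exponential inequality show that
the error is small at all frequencies at once. The $m$-dependent sums are then smoothed by
a little Gaussian noise, as in Einmahl \cite{einmahl}, and compared with normal vectors. We
follow this plan with thresholds $x$ in place of frequencies, and two further steps are
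needed. First, the errors no longer have a small common envelope, so we enlarge the
conditioning window in stages and use monotonicity in $x$ at each stage. Second, the
Gaussian comparison has to treat all thresholds jointly, with no lower bound on the
covariance.

The gain matters for local statistics. Let
$\hat f(x)=(nh)^{-1}\sum_{k\le n}w((x-X_k)/h)$ be a density estimator with a compactly
supported $C^1$ kernel $w$. Then
\[
\hat f(x)-\ep\hat f(x)=(nh)^{-1}\int R(x-hy,n)w'(y)\,dy,
\]
so (\ref{goal}) gives a Gaussian approximation with error $O(r_n/(nh))$, simultaneously in
$x$ and $h$. Extreme value limits of the Bickel--Rosenblatt type \cite{br} live on the scale
$(nh\log (1/h))^{-1/2}$, and the error is negligible there if $r_n^2\log n=o(nh)$. With
$r_n=n^{1/3}$ this excludes all bandwidths below $n^{-1/3}$. With $r_n=(\log n)^6$ it only
asks that $nh/(\log n)^{13}\to\infty$.

Section 2 states the results and Section 3 contains the $m$-dependent approximation. The
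two theorems are proved in Sections 4 and 5, and the Gaussian coupling in Section 6. The
letters $C,c$ stand for positive constants that may change from line to line and never
depend on $n$ or $m$. We write $\|\cdot\|_q$ for the $L^q$ norm. The symbol $|\cdot|$ denotes
the Euclidean norm of a vector or tensor, or the size of a finite set.

\section{Main results}

We measure dependence by applying the physical dependence measure of Wu \cite{wu05} to
indicators. The notation is as follows.
\begin{itemize}
\item $X_k^*$ is obtained from $X_k$ by replacing $\varepsilon_0$ with an independent copy.
\item $\tau_k=\sup_x\pr\big(I\{X_k\le x\}\ne I\{X_k^*\le x\}\big)$, $k\in\Z$.
\item $\theta_k=\tau_k^{1/2}$ and $\Theta_m=\sum_{|k|\ge m}\theta_k$.
\end{itemize}
The series defining $\Gamma$ converges absolutely when $\Theta_0<\infty$; see Lemma
\ref{mart}. No assumption is made on $F$.

\begin{theorem}\label{main}
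Let $X_k$ be given by (\ref{model}).

\noindent(i) Suppose that $\tau_k=O(\exp(-c|k|^{\gamma}))$ for some $c>0$ and
$0<\gamma\le1$. Then, on an enlarged probability space, there is a Kiefer process $K$ with
covariance $\Gamma$ such that
\[
\sup_x|R(x,n)-K(x,n)|=O\big((\log n)^{5+1/\gamma}\big)\quad\mbox{a.s.}
\]
(ii) Suppose that
\begin{equation}\label{poly}
\tau_k=O(|k|^{-p})\quad\mbox{for some }p>2.
\end{equation}
Then there is such a process $K$ for which, almost surely,
\[
\sup_x|R(x,n)-K(x,n)|=O(n^{1/p+\delta})\quad\mbox{for every }\delta>0.
\]
\end{theorem}

\begin{remark}
For every $h>0$,
\[
\tau_k\le\sup_x\pr(|X_0-x|\le h)+\pr(|X_k-X_k^*|>h).
\]
Hence the rate is $(\log n)^6$ whenever $F$ is H\"older continuous and
$\ep|X_k-X_k^*|^r$ decays geometrically for some $r>0$. The latter property holds under the
geometric moment contraction studied in \cite{ws}. The same rate applies to
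$b^k\xi\bmod1$, with $\xi$ uniform and $b\ge2$ an integer; the innovations are the digits of
$\xi$.
\end{remark}

\begin{remark}
Let $X_k=\sum_ja_j\varepsilon_{k-j}$, where $a_0\neq0$ and $\varepsilon_0$ is integrable and
has a bounded density. Conditioning on everything except $\varepsilon_k$ gives
$\tau_k\le C|a_k|$ for $k\ne0$. Thus (\ref{poly}) holds if $a_k=O(|k|^{-p})$.
\end{remark}

The next theorem shows that the exponent in part (ii) cannot be lowered.

\begin{theorem}\label{lower}
For every $p>2$ there is a sequence (\ref{model}), with a bounded marginal density and
satisfying (\ref{poly}), such that for every coupling with a Kiefer process $K$,
\[
\limsup_{n\to\infty}\,(n\log n)^{-1/p}\sup_x|R(x,n)-K(x,n)|>0\quad\mbox{a.s.}
\]
\end{theorem}

\begin{remark}
The two theorems determine the best power of $n$ under (\ref{poly}) for every $p>2$. We do
not claim that the power of $\log n$ in part (i) is optimal. Our conditions do not imply
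strong mixing, as the example $2^k\xi\bmod 1$ shows. Conversely, our proof uses the
representation (\ref{model}) and does not cover all absolutely regular sequences.
\end{remark}

\section{Inequalities for empirical processes of stationary sequences}

We first reduce to uniform marginals. Attach to each $\varepsilon_k$ an independent uniform
variable $\zeta_k$, and put $U_k=F(X_k-)+\zeta_k(F(X_k)-F(X_k-))$. Then $U_k$ is uniform
and, almost surely, $I\{X_k\le x\}=I\{U_k\le F(x)\}$ for all $x$. For $0<s<1$ and
$x=F^{-1}(s)$, the variable $I\{U_k\le s\}$ is a.s.\ a function of $\zeta_k$,
$I\{X_k<x\}$ and $I\{X_k\le x\}$. So passing to $U_k$ at most doubles $\tau_k$ for $k\neq0$.
In Sections 3 and 4 we therefore assume that $X_k$ is uniform on $[0,1]$. We also assume
$\Theta_0<\infty$.

Write $I_k(s)=F_{k,\infty}(s)=I\{X_k\le s\}$, and let
\[
F_{k,\ell}(s)=\pr(X_k\le s\mid\varepsilon_{k-\ell},\dots,\varepsilon_{k+\ell}),\qquad
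R_\ell(s,n)=\sum_{k=1}^n(F_{k,\ell}(s)-s).
\]
We use regular versions, so that each $F_{k,\ell}$ is a distribution function. Let $\ep_j$
denote integration over $\varepsilon_j$ alone. By Jensen's inequality,
\begin{equation}\label{basic}
\|I_k(s)-\ep_jI_k(s)\|_2\le\theta_{k-j}.
\end{equation}
The first bound in the next lemma is the $L^2$ case of Lemma 3.1 and Remark 3.2 in \cite{ll}.

\begin{lemma}\label{approx}
For every $s\in[0,1]$, $\ell\ge1$ and finite interval $W\subset\Z$,
\[
\Big\|\sum_{k\in W}(I_k(s)-F_{k,\ell}(s))\Big\|_2\le|W|^{1/2}\Theta_\ell,\qquad
\|I_k(s)-F_{k,\ell}(s)\|_1\le2\sum_{|j|>\ell}\tau_j.
\]
\end{lemma}

\begin{proof}
Enlarge the window $[k-\ell,k+\ell]$ one point at a time, alternately on the left and on the
right. This gives $I_k-F_{k,\ell}=\sum_{|j|>\ell}r_{k,j}$, where $r_{k,j}$ is the change in
the conditional expectation when $\varepsilon_{k-j}$ is added. It is a conditional
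expectation of $I_k-\ep_{k-j}I_k$, so $\|r_{k,j}\|_2\le\theta_j$.

We have $\ep_{k-j}r_{k,j}=0$, and $k-j$ is an endpoint of the window on which $r_{k,j}$
depends. Hence, for fixed $j$, the $r_{k,j}$ are orthogonal in $k$. The first bound follows
by summing over $j$. For fixed $k$ they are orthogonal in $j$. Since $I_k$ is an indicator,
\[
\ep|I_k-F_{k,\ell}|=2\ep F_{k,\ell}(1-F_{k,\ell})=2\ep(I_k-F_{k,\ell})^2
\le2\sum_{|j|>\ell}\theta_j^2.\qedhere
\]
\end{proof}

Next we record a martingale approximation of the kind used by Wu \cite{wu07}. Put
$\mathcal P_j=\ep[\,\cdot\mid\varepsilon_i,i\le j]-\ep[\,\cdot\mid\varepsilon_i,i<j]$ and
\[
D_j(s)=\sum_{k\in\Z}\mathcal P_jI_k(s),\qquad H(s,n)=\sum_{j=1}^nD_j(s).
\]

\begin{lemma}\label{mart}
(i) The series $\Gamma(s,t)$ converges absolutely, and
$\ep D_i(s)D_j(t)=\Gamma(s,t)I\{i=j\}$.

\noindent(ii) $\|R(s,n)-H(s,n)\|_2^2\le6\sum_{l=1}^n\Theta_l^2$.

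\noindent(iii) Under (\ref{poly}), $\|D_0(s)-D_0(t)\|_2\le C|s-t|^{1/2-1/p}$.
\end{lemma}

\begin{proof}
The $\mathcal P_j$ are mutually orthogonal projections, and
$\|\mathcal P_jI_k(s)\|_2\le\theta_{k-j}$ by (\ref{basic}). Sum the identity
$\Cov(I_0(s),I_k(t))=\sum_j\ep\,\mathcal P_jI_0(s)\mathcal P_jI_k(t)$ over $k$. The double
series is absolutely bounded by $\Theta_0^2$, and stationarity gives (i).

For $1\le j\le n$, the norm of $\mathcal P_j(R(s,n)-H(s,n))$ is at most
$\Theta_j+\Theta_{n+1-j}$. If $j$ is at distance $l\ge1$ from $[1,n]$, its square is at most
$(\Theta_l-\Theta_{l+n})^2\le\Theta_l^2-\Theta_{l+n}^2$. Adding the squares gives (ii).

Finally, $\|D_0(s)-D_0(t)\|_2\le\sum_k\min(2\theta_k,|s-t|^{1/2})$. Split this sum at
$|k|=|s-t|^{-1/p}$ to obtain (iii).
\end{proof}

We shall use the following elementary fact twice. If $T$ is a sum of independent variables
with values in $[0,1]$, then $\ep e^T\le e^{2\ep T}$. Therefore
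\begin{equation}\label{chern}
\pr(T>2\ep T+x)\le e^{-x},\qquad\|T\|_q\le2\ep T+q\quad(q\ge1).
\end{equation}

Fix $n\ge2$ and $1\le m\le n$. From now on $W$ ranges over the subintervals of
$\{1,\dots,n\}$. Let $\G_M=\{0,1/M,\dots,1\}$ and
\[
\omega=\max\sum_{k\in W}\big(F_{k,m}(a/M)-F_{k,m}((a-1)/M)\big),
\]
where the maximum is over integers $1\le a\le M\le n^2$ and intervals with $|W|\le Mm$.
Split each sum into residue classes modulo $2m+1$. A class contains at most $M$ terms, which
are independent and have mean $1/M$. At most $n^7$ nonempty classes occur in all. So
(\ref{chern}) gives
\begin{equation}\label{osc}
\pr\big(\omega>3m(2+7\log n+x)\big)\le e^{-x},\qquad\ep\omega\le Cm\log n.
\end{equation}
For $m\le\ell\le\infty$, set
\[
\Delta(\ell)=\max_W\sup_s\Big|\sum_{k\in W}(F_{k,\ell}(s)-F_{k,m}(s))\Big|.
\]
In particular, $\Delta(m)=0$ and $\max_{k\le n}\sup_s|R(s,k)-R_m(s,k)|\le\Delta(\infty)$.
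The following lemma plays the role of Lemma 3.4 in \cite{ll}.

\begin{lemma}\label{unif}
Let $n$ be large.

\noindent(i) Under the condition of Theorem \ref{main}(i), let
$m=\lceil C_0(\log n)^{1/\gamma}\rceil$ with $C_0$ large enough. Then
$\pr(\Delta(\infty)>Cm\log n)\le C/n$.

\noindent(ii) Under (\ref{poly}), let $m=\lceil n^{1/p+\delta}\rceil$ with
$0<\delta<1/2-1/p$. Then
$\pr(\Delta(\infty)>m(\log n)^{C_\delta})\le C_\delta n^{-\delta}$.
\end{lemma}

\begin{proof}
For $m\le\ell<\ell'\le\infty$, write
$Y(s,W)=\sum_{k\in W}(F_{k,\ell'}(s)-F_{k,\ell}(s))$. Suppose that $s$ lies between
consecutive points $s_-,s_+$ of $\G_M$. By monotonicity,
\[
Y(s_-,W)-J\le Y(s,W)\le Y(s_+,W)+J,\qquad
J=\sum_{k\in W}(F_{k,\ell}(s_+)-F_{k,\ell}(s_-)).
\]
If $M\le n^2$ and $|W|\le Mm$, then $J\le2\Delta(\ell)+\omega$, and hence
\begin{equation}\label{brack}
\sup_s|Y(s,W)|\le\max_{s\in\G_M}|Y(s,W)|+2\Delta(\ell)+\omega.
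\end{equation}
The $L^1$ bound of Lemma \ref{approx} and Markov's inequality give
\begin{equation}\label{grid}
\pr\Big(\max_W\max_{s\in\G_M}|Y(s,W)|>m\Big)\le\frac{CMn}{m}\sum_{|j|>\ell}\tau_j.
\end{equation}
Part (i) follows from (\ref{osc})--(\ref{grid}) with $\ell=m$, $\ell'=\infty$ and $M=n$.

For (ii), call an event likely if its complement has probability at most
$C_\delta n^{-\delta}$. Put $b=\lceil n^\delta\rceil$ and $\ell_r=b^rm$. Let $r_0$ be the
first $r$ with $\ell_r\ge n$, so that $r_0\le1+1/\delta$. We claim that the event
\begin{equation}\label{ind}
\Delta(\ell_r)\le C_rm(\log n)^{r+1}
\end{equation}
is likely for each $r\le r_0$. This is clear for $r=0$. Assume it for some $r<r_0$, and take
$\ell=\ell_r$, $\ell'=\ell_{r+1}$.

We first treat short intervals. With $M=2\ell'/m\le n^2$, the right side of (\ref{grid}) is
at most
\[
Cbn\,m^{-2}\ell^{2-p}\le Cbn\,m^{-p}\le Cn^{-\delta}.
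\]
By (\ref{osc}), (\ref{brack}) and (\ref{ind}), it is therefore likely that
\begin{equation}\label{short}
\sup_s|Y(s,W)|\le x:=C_r'm(\log n)^{r+1}\quad\mbox{whenever }|W|\le2\ell'.
\end{equation}

Now cut $\{1,\dots,n\}$ into consecutive intervals $W_1,W_2,\dots$ of length $2\ell'$, the
last one possibly shorter. Fix $s$, and let $\xi_j=Y(s,W_j)$ and
$\bar\xi_j=\xi_jI\{|\xi_j|\le x\}$. The $\xi_j$ are centered, and those with indices of the
same parity are independent. By Lemma \ref{approx},
\[
\sum_j\ep\xi_j^2\le4n\Theta_m^2\le Cm^2,\qquad
\sum_j|\ep\bar\xi_j|\le x^{-1}\sum_j\ep\xi_j^2\le Cm.
\]
Bernstein's inequality, applied to each parity, gives
$\pr(|\sum_{j\le i}\bar\xi_j|>Cx\log n)\le n^{-4}$ for every $i$. Take the union over $i$ and
over $s\in\G_n$. On the event (\ref{short}) we have $\bar\xi_j=\xi_j$, and an incomplete
block contributes at most $x$. Thus it is likely that $|Y(s,W)|\le Cx\log n$ for all $W$ and
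all $s\in\G_n$. Using (\ref{brack}) with $M=n$ and
$\Delta(\ell')\le\Delta(\ell)+\max_W\sup_s|Y(s,W)|$, we obtain (\ref{ind}) for $r+1$.

Finally, take $\ell=\ell_{r_0}$, $\ell'=\infty$ and $M=\ell/m$. Then (\ref{brack}) applies to
every $W$, and the right side of (\ref{grid}) is at most $Cnm^{-p}$. Hence it is likely that
$\Delta(\infty)\le3\Delta(\ell_{r_0})+m+\omega$. This proves (ii).
\end{proof}

\section{Proof of Theorem 2.1}

After blocking, $R_m$ is a sum of terms that each depend on two consecutive members of an
independent sequence. The following coupling for such sums is proved in Section 6.

\begin{lemma}\label{coup}
Let $\eta_0,\dots,\eta_N$ be independent, $N\ge2$. Let $V_i=V_i(\eta_{i-1},\eta_i)$,
$1\le i\le N$, be centered random vectors in $\R^d$ with $|V_i|\le L$, and put
$S=\sum_iV_i$. Let $\U$ be a finite subset of the unit ball that spans $\R^d$, and let
$q=\max(2,\log|\U|)$. Then $S$ can be coupled with a centered Gaussian vector $G$ having the
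same covariance matrix, so that
\[
\ep\max_{u\in\U}|u\cdot(S-G)|\le CLq(\log N)^{3/2},
\]
where $C$ is an absolute constant.
\end{lemma}

We use it to construct the Kiefer process on a finite time interval.

\begin{lemma}\label{finite}
Assume (\ref{poly}). Let $n=2^\nu$ and $1\le m\le n/6$. There is a Kiefer process
$(K(\cdot,k))_{k\le n}$ with covariance $\Gamma$, which is a measurable function of
$\varepsilon_1,\dots,\varepsilon_n$ and an independent uniform variable, such that
\[
\ep\max_{k\le n}\sup_s|R_m(s,k)-K(s,k)|
\le Cm\nu^{9/2}+C\nu^{1/2}\big(n^{1/2}\Theta_m+n^{2/p-1/2}\big).
\]
\end{lemma}

\begin{proof}
Let $N=\lfloor n/(2m)\rfloor-1$ and $\eta_i=(\varepsilon_k:2im<k\le2(i+1)m)$,
$0\le i\le N$. For $1\le i\le N$, define a signed measure $\mu_i$ by
\[
\mu_i((0,s])=\sum_{(2i-1)m<k\le(2i+1)m}(F_{k,m}(s)-s).
\]
It is centered, depends only on $(\eta_{i-1},\eta_i)$, and has total variation at most $4m$.
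Let $T(s,k)$ be the sum of $\mu_i((0,s])$ over those $1\le i\le N$ with $(2i+1)m\le k$. Then
\begin{equation}\label{RT}
|T(s,k)-R_m(s,k)|\le4m,\qquad k\le n.
\end{equation}

We encode $T$ by dyadic rectangles, a familiar device in discrepancy theory (cf.\
\cite{mnt}). Let $I$ range over the dyadic intervals $(a2^{-l},(a+1)2^{-l}]\subset(0,1]$
with $l\le2\nu$, and let $J$ range over the dyadic subintervals of $\{1,\dots,n\}$. Put
\[
V_i=\big(\mu_i(I)\,\mathbf 1_J(i)\big)_{I,J},\qquad S=\sum_{i=1}^NV_i.
\]
Intervals of the same length are disjoint, so $|V_i|^2\le(2\nu+1)(\nu+1)(4m)^2$. For
$s\in\G_{n^2}$, the set $(0,s]$ is a disjoint union of at most $2\nu+1$ intervals $I$. An
initial segment of $\{1,\dots,n\}$ is a disjoint union of at most $\nu+1$ intervals $J$.
Hence $T(s,k)=w_{s,k}\cdot S$ for a deterministic zero-one vector with $|w_{s,k}|\le3\nu$.

Let $\U$ consist of the vectors $w_{s,k}/(3\nu)$ and the coordinate vectors. Lemma
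\ref{coup} applies with $L\le Cm\nu$ and $q\le C\nu$, and gives
\begin{equation}\label{TG}
\ep\max_{k\le n}\max_{s\in\G_{n^2}}|T(s,k)-w_{s,k}\cdot G|\le Cm\nu^{9/2}.
\end{equation}

To pass from $G$ to a Kiefer process, take on a separate space an isonormal Gaussian process
$\Psi$, indexed by the square integrable functions of the innovations. Let
$\tilde G=\Psi(S)$, coordinate by coordinate, and $\tilde K(s,k)=\Psi(H(s,k))$. Then
$\tilde G$ has the law of $G$. By Lemma \ref{mart}(i), (iii) and Kolmogorov's criterion,
$\tilde K$ has a continuous version, which is a Kiefer process with covariance $\Gamma$.

Glue the laws of $(S,G)$ and $(\tilde G,\tilde K)$ along their common marginal. By the
transfer theorem \cite[Theorem 6.10]{kall}, the resulting pair $(G,K)$ can be realized as a
function of $S$ and an independent uniform variable. Note that $S$ depends only on
$\varepsilon_1,\dots,\varepsilon_n$.

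The variable $K(s,k)-w_{s,k}\cdot G$ is centered Gaussian. By Lemmas \ref{approx} and
\ref{mart}(ii) and by (\ref{RT}), its standard deviation is
\[
\|H(s,k)-T(s,k)\|_2\le(6m\Theta_0^2+6n\Theta_m^2)^{1/2}+n^{1/2}\Theta_m+4m.
\]
There are at most $2n^3$ pairs $(s,k)$, so
\begin{equation}\label{GK}
\ep\max_{k\le n}\max_{s\in\G_{n^2}}|K(s,k)-w_{s,k}\cdot G|
\le C\nu^{1/2}(m+n^{1/2}\Theta_m).
\end{equation}

It remains to leave the grid. Let $s_-$ be the largest point of $\G_{n^2}$ not exceeding
$s$. By monotonicity, $|R_m(s,k)-R_m(s_-,k)|\le\omega+1$. Dyadic chaining and Lemma
\ref{mart}(iii) give
\[
\ep\max_{k\le n}\sup_s|K(s,k)-K(s_-,k)|
\le C\sum_{l>2\nu}(nl)^{1/2}2^{-l(1/2-1/p)}\le C\nu^{1/2}n^{2/p-1/2}.
\]
Together with (\ref{osc}) and (\ref{RT})--(\ref{GK}), this proves the lemma.
\end{proof}

We now prove the theorem. Divide the positive integers into consecutive segments of lengths
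$n_1,n_2,\dots$, where $n_j=2^{2^j}$ in case (i) and $n_j=2^j$ in case (ii). On the $j$th
segment apply Lemma \ref{finite} to the shifted sequence, with $n=n_j$, with $m=m_j$ as in
Lemma \ref{unif}, and with a new uniform variable. In case (i) we use it with $p=4$. On
finitely many initial segments, take any Kiefer process independent of everything else.

The Gaussian pieces are functions of disjoint sets of independent variables. Hence they are
independent, and their increments join into a single Kiefer process $K$. Let $E_j$ be the
largest difference, over all $s$ and all times in the $j$th segment, between the increments
of $R$ and $K$ from the start of that segment. If $n$ lies in the $j$th segment, then
\begin{equation}\label{sum}
n\ge n_{j-1},\qquad\sup_s|R(s,n)-K(s,n)|\le E_1+\dots+E_j.
\end{equation}
In both cases $n_j^{1/2}\Theta_{m_j}+n_j^{2/p-1/2}\le Cm_j$. So the bound in Lemma
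\ref{finite} is at most $Cm_j(\log n_j)^{9/2}$.

In case (i), Markov's inequality and Lemma \ref{unif}(i) give
\[
\pr\big(E_j>Cm_j(\log n_j)^5\big)\le C(\log n_j)^{-1/2}\le C2^{-j/2}.
\]
By the Borel--Cantelli lemma, $E_j=O((\log n_j)^{5+1/\gamma})$ a.s. Since
$\log n_j=2\log n_{j-1}$, part (i) follows from (\ref{sum}).

In case (ii), fix a small $\delta>0$. Markov's inequality and Lemma \ref{unif}(ii) give
$\pr(E_j>n_j^{1/p+2\delta})\le j^{-2}$ for all $j\ge j(\delta)$. We may use a different
$\delta=\delta_j$ on each segment. Choose $\delta_j\to0$ so slowly that $j\ge j(\delta_j)$
for all large $j$. Then, almost surely, $E_j\le n_j^{1/p+2\delta_j}$ for all large $j$, and
(\ref{sum}) gives part (ii). \qed

\section{Proof of Theorem 2.2}

As in the classical Erd\H{o}s--R\'enyi argument, we exhibit long runs that a Gaussian
process cannot follow. Let $\varepsilon_k=(\xi_k,\lambda_k)$ have independent components,
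with $\xi_k$ uniform on $(0,1)$ and $\lambda_k$ a nonnegative integer such that
$\pr(\lambda_k>j)=(j+2)^{-p}$ for $j\ge0$. Define
\[
X_k=\xi_k+I\{\lambda_{k-j}>j\mbox{ for some }j\ge0\}.
\]
The marginal density is bounded by one, and $F(1)=\prod_{j\ge0}(1-(j+2)^{-p})>0$. For $k<0$
we have $X_k=X_k^*$. For $k>0$, the two can differ only if $\lambda_0$ or its copy exceeds
$k$. Thus (\ref{poly}) holds.

Let $l_n=\lceil(n\log n)^{1/p}\rceil$. The events $\{\lambda_n>l_n\}$ are independent and
their probabilities have infinite sum, so infinitely many of them occur a.s. When
$\lambda_n>l_n$, all of $X_{n+1},\dots,X_{n+l_n}$ exceed one, and
\[
R(1,n+l_n)-R(1,n)=-F(1)l_n.
\]
On the other hand, $K(1,n+l_n)-K(1,n)$ is centered Gaussian with variance $O(l_n)$. By the
Borel--Cantelli lemma it is $o(l_n)$ a.s. Hence, infinitely often,
$|R(1,\cdot)-K(1,\cdot)|\ge F(1)l_n/3$ at one of the times $n$ and $n+l_n$. Since
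$l_n=o(n)$, the theorem follows. \qed

\section{Proof of Lemma 4.1}

We interpolate between $S$ and $G$ and use local resampling, as in Stein's method (cf.\
R\"ollin \cite{rollin}). The derivative along the interpolation is expanded in Hermite
polynomials. This device is taken from Bonis \cite{bonis}; see also Fang and Koike
\cite{fk}. For independent bounded vectors and the Euclidean distance, a related coupling is
due to Eldan, Mikulincer and Zhai \cite{emz}. To avoid a power of $d$, we split the spectrum
of the covariance into dyadic bands and integrate by parts only in the directions of larger
variance. All constants in this section are absolute.

By scaling, assume $L=1$. Put $\Sigma=\Cov(S)$ and $|x|_\U=\max_{u\in\U}|u\cdot x|$, which is
a norm. Since $|\U|^{1/q}\le e$, every random vector $v$ satisfies
\begin{equation}\label{maxq}
\ep|v|_\U\le e\max_{u\in\U}\|u\cdot v\|_q.
\end{equation}
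By Kantorovich--Rubinstein duality, it suffices to prove
\begin{equation}\label{dual}
|\ep f(S)-\ep f(G)|\le Cq(\log N)^{3/2}
\end{equation}
for all $f$ that are $1$-Lipschitz for $|\cdot|_\U$. After convolution with a narrow
Gaussian, we may assume that $f$ has bounded derivatives of every positive order. We then
have $|v\cdot\nabla f|\le|v|_\U$.

Take $S$, $G$ and a standard normal vector $Z$ independent, and let
\[
\Phi(t)=\ep f\big(\sqrt{1-t}\,S+\sqrt t\,G+\sqrt q\,Z\big).
\]
We have $|S|\le N$, and $\operatorname{tr}\Sigma\le3N$ because the $V_i$ are $1$-dependent.
So (\ref{maxq}) gives
\[
|\Phi(1/N)-\ep f(S)|+|\Phi(1)-\ep f(G)|\le Cq.
\]
Thus (\ref{dual}) will follow from
\begin{equation}\label{deriv}
|\Phi'(t)|\le Cq(\log N)^{1/2}/t,\qquad0<t<1.
\end{equation}
Fix $t$. Put $b=\sqrt{1-t}$, $A=t\Sigma+qI_d$ and $\varphi(x)=\ep f(x+A^{1/2}Z)$. Then
\begin{equation}\label{heat}
\Phi'(t)=\frac12\ep\operatorname{tr}\big(\Sigma\nabla^2\varphi(bS)\big)
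-\frac1{2b}\ep\,S\cdot\nabla\varphi(bS).
\end{equation}

\medskip\noindent{\it Step 1: resampling.}
The matrix $\sum_i\Cov(V_i)$ need not be dominated by a multiple of $\Sigma$. We therefore
work with the Hoeffding decomposition $S=\sum_\alpha S_\alpha$, where $\alpha$ ranges over the
sets $\{i\}$ and $\{i-1,i\}$ contained in $\{0,\dots,N\}$. With $V_0=V_{N+1}=0$, its terms are
\[
S_{\{i\}}=\ep[V_i+V_{i+1}\mid\eta_i],\qquad
S_{\{i-1,i\}}=V_i-\ep[V_i\mid\eta_{i-1}]-\ep[V_i\mid\eta_i].
\]
We have $|S_\alpha|\le3$, and $S_\alpha$ integrates to zero in each $\eta_i$ with
$i\in\alpha$. Hence $\Sigma=\sum_\alpha\Cov(S_\alpha)$.

Let $\eta',\eta''$ be copies of $\eta=(\eta_0,\dots,\eta_N)$ and let $\rho,\rho'$ be uniform
on $[0,1]$, with $\eta,\eta',\eta'',\rho,\rho',Z$ independent. For $0\le i\le N$, obtain
$S_i'$ from $S$ by replacing $\eta_{i-1},\eta_i,\eta_{i+1}$ with their primed copies (indices
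outside $[0,N]$ are ignored). Obtain $S_i''$ from $S_i'$ by replacing $\eta_i'$ with
$\eta_i''$. Set
\[
a_i^1=\sum_{\alpha:\,\max\alpha=i}S_\alpha(\eta'),\qquad a_i^2=S_i'-S_i'',\qquad
a_i^3=\rho S_i'+(1-\rho)S_i''-S.
\]
The pair $(a_i^1,S_i')$ has the law of $(\sum_{\max\alpha=i}S_\alpha,S)$. Moreover, $a_i^1$
integrates to zero in $\eta_i'$, a variable that does not occur in $S_i''$. It follows that
$\sum_i\ep\,a_i^1(a_i^2)^{\top}=\Sigma$ and
\begin{align*}
\ep\,S\cdot\nabla\varphi(bS)
&=\sum_i\ep\,a_i^1\cdot\big(\nabla\varphi(bS_i')-\nabla\varphi(bS_i'')\big)\\
&=b\sum_i\ep\,\nabla^2\varphi(bS+ba_i^3)[a_i^1,a_i^2].
\end{align*}
The vectors $a_i^1,a_i^2$ depend only on $\eta',\eta''$, so they are independent of $S$.
Therefore
\[
\ep\operatorname{tr}\big(\Sigma\nabla^2\varphi(bS)\big)
=\sum_i\ep\,\nabla^2\varphi(bS)[a_i^1,a_i^2].
\]
Substituting in (\ref{heat}), we get
\begin{equation}\label{third}
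\Phi'(t)=-\frac b2\sum_i\ep\,\nabla^3\varphi(bS+h_i)[a_i^1,a_i^2,a_i^3],\qquad
h_i=b\rho'a_i^3.
\end{equation}

Each $a_i^r$ is a combination, with coefficients in $[-1,1]$, of boundedly many vectors.
Each of these has the law of some $S_\alpha$ with $\alpha$ meeting $\{i-1,i,i+1\}$. Hence, for
$r=1,2,3$ and $x\in\R^d$,
\begin{equation}\label{dom}
|a_i^r|\le C,\qquad\sum_i\ep(x\cdot a_i^r)^2\le Cx^{\top}\Sigma x.
\end{equation}
Let $\ep'$ denote integration over $\eta',\eta'',\rho,\rho'$. The variable
$\ep'(x\cdot a_i^r)^2$ lies in $[0,C|x|^2]$ and depends only on
$\eta_{i-2},\dots,\eta_{i+2}$. Splitting the indices modulo $5$ and using (\ref{chern}) and
(\ref{dom}), we obtain
\begin{equation}\label{conddom}
\Big\|\sum_i\ep'(x\cdot a_i^r)^2\Big\|_q\le C(x^{\top}\Sigma x+q|x|^2)
\le Ct^{-1}x^{\top}Ax.
\end{equation}

\medskip\noindent{\it Step 2: spectral bands and integration by parts.}
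Let $\Pi_j$ be the spectral projection of $A$ for the interval $[2^jq,2^{j+1}q)$, $j\ge0$,
and let $Q_j=\sum_{l\ge j}\Pi_l$. Then $Q_0=I_d$, and at most $C\log N$ of the $\Pi_j$ are
nonzero. Telescoping $Q_j^{\otimes3}-Q_{j+1}^{\otimes3}$ gives
\begin{equation}\label{bands}
I_d^{\otimes3}=\sum_j\big(\Pi_j\otimes Q_j\otimes Q_j+Q_{j+1}\otimes\Pi_j\otimes Q_j
+Q_{j+1}\otimes Q_{j+1}\otimes\Pi_j\big).
\end{equation}
Apply this to $a_i^1\otimes a_i^2\otimes a_i^3$ in (\ref{third}), and consider the term in
which $\Pi_j$ acts on $a_i^r$. The other two arguments have the form $Qa_i^{r'}$ and
$Q'a_i^{r''}$ with $Q,Q'\in\{Q_j,Q_{j+1}\}$. Since $\nabla^3\varphi$ is symmetric, we may
label them so that $r'\in\{1,2\}$. Put
\[
y_i=A^{-1/2}Qa_i^{r'},\qquad z_i=A^{-1/2}Q'a_i^{r''},\qquad w_i=A^{-1/2}h_i.
\]
The vector $y_i$ does not depend on $\eta$, the projection $Q$ commutes with $A$, and
$\Sigma\le A/t$. So (\ref{dom}) yields the deterministic bounds
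\begin{equation}\label{yzw}
\sum_i\ep'(x\cdot y_i)^2\le\frac{C|x|^2}{t},\qquad|z_i|^2\le\frac{C}{2^jq},\qquad
|w_i|^2\le\frac Cq.
\end{equation}

Let $\Lambda(w)=\exp(w\cdot Z-|w|^2/2)$. Shifting the Gaussian measure shows that, for
deterministic $a,x,h$,
\[
a\cdot\nabla\varphi(x+h)=\ep\big[a\cdot\nabla f(x+A^{1/2}Z)\,\Lambda(A^{-1/2}h)\big].
\]
Differentiate this twice in $h$. Together with (\ref{third}) and (\ref{bands}), it gives
\begin{equation}\label{vel}
\Phi'(t)=-\frac b2\,\ep\big[v\cdot\nabla f(bS+A^{1/2}Z)\big],\qquad
v=\sum_j\sum_{r=1}^3v_{j,r},
\end{equation}
where
\[
v_{j,r}=\sum_i\ep'\big[\Pi_ja_i^r\;\nabla^2\Lambda(w_i)[y_i,z_i]\big]
\]
is a function of $(\eta,Z)$.

\medskip\noindent{\it Step 3: moments of $v$.}
For a tensor $T$ of order $k$, let $\mathcal H_k(T)$ be its scalar product with the Hermite
tensor $\nabla^k\Lambda(0)$. This is an element of the $k$th Wiener chaos of $Z$.
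Orthogonality of Hermite polynomials and Nelson's hypercontractive inequality (see
\cite[Chapters 3 and 5]{janson}) give, for deterministic $T$,
\begin{equation}\label{hyper}
\|\mathcal H_k(T)\|_q\le(q-1)^{k/2}\|\mathcal H_k(T)\|_2\le q^{k/2}\sqrt{k!}\,|T|.
\end{equation}
Fix $u\in\U$. The Taylor series of $\nabla^2\Lambda$ at zero shows that
\[
u\cdot v_{j,r}=\sum_{k\ge0}\frac{\mathcal H_{k+2}(T_k)}{k!},\qquad
T_k=\sum_i\ep'\big[(\Pi_ju\cdot a_i^r)\,y_i\otimes z_i\otimes w_i^{\otimes k}\big].
\]
The series may be interchanged with $\ep'$ by (\ref{hyper}), because all the vectors involved
are bounded. The tensors $T_k$ depend only on $\eta$.

By the first bound in (\ref{yzw}) and the Cauchy--Schwarz inequality, real random variables
$\beta_i$ satisfy
\[
\Big|\sum_i\ep'\beta_iy_i\Big|^2\le Ct^{-1}\sum_i\ep'\beta_i^2.
\]
Apply this to each coordinate of $(\Pi_ju\cdot a_i^r)\,z_i\otimes w_i^{\otimes k}$ and add
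the results. The other two bounds in (\ref{yzw}) then give
\[
|T_k|^2\le\frac Ct\cdot\frac1{2^jq}\Big(\frac Cq\Big)^k\sum_i\ep'(\Pi_ju\cdot a_i^r)^2.
\]
By (\ref{conddom}) with $x=\Pi_ju$, the last sum has $L^q$ norm at most
$Ct^{-1}2^jq|\Pi_ju|^2$. The factors $2^jq$ cancel, and
\[
\big\||T_k|\big\|_q\le Ct^{-1}|\Pi_ju|\,(C/q)^{k/2}.
\]
Using (\ref{hyper}) conditionally on $\eta$, we conclude that
\[
\|u\cdot v_{j,r}\|_q\le\frac{Cq|\Pi_ju|}{t}\sum_{k\ge0}\frac{C^{k/2}\sqrt{(k+2)!}}{k!}
\le\frac{Cq|\Pi_ju|}{t}.
\]
Since $\sum_j|\Pi_ju|^2\le1$, we have $\sum_j|\Pi_ju|\le C(\log N)^{1/2}$. Now (\ref{vel})
and (\ref{maxq}) give $|\Phi'(t)|\le\ep|v|_\U\le Cq(\log N)^{1/2}/t$. This is (\ref{deriv}),
and the lemma is proved. \qed

\end{document}
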